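\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hdim}{\textup{H-dim}}
\newcommand{\wV}{\widetilde{V}}
\newcommand{\wU}{\widetilde{U}}

\begin{document}

\title[Neighborhoods of the Mandelbrot set]{Neighborhoods of the Mandelbrot set with logarithmically large area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the area of the $r$-neighborhood of the Mandelbrot set exceeds the area of the set itself by at least $(\log 1/r)^{-C}$. Shishikura's theorem on the Hausdorff dimension gives the bound $r^\varepsilon$ for the neighborhoods of the boundary, so a power of $r$ is improved to a power of the logarithm. The proof follows thick hyperbolic sets out of a nest of Mandelbrot copies, which shrinks to a Feigenbaum parameter of Avila and Lyubich.
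\end{abstract}

\maketitle

\section{Introduction}

The \textit{Mandelbrot set} $M$ consists of the parameters $c\in\C$ for which the Julia set of $P_c(z)=z^2+c$ is connected. For all other parameters the Julia set is a Cantor set. We write $N_r(X)$ for the open $r$-neighborhood of a set $X\subset\C$. The area of $N_r(\partial M)$ measures how thick the boundary of $M$ is. It would have order $r$ for a smooth curve, and it stays away from zero for a set of positive area.

Shishikura proved that $\partial M$ has Hausdorff dimension two \cite{Shi98}. Consequently,
\begin{equation}\label{equ:shi}
\area N_r(\partial M)\geq r^{\varepsilon}\quad\text{for each }\varepsilon>0\text{ and all small }r.
\end{equation}
His theorem has been carried over to many other parameter spaces (see \cite{Tan98}, \cite{McM00} and \cite{Gau12}), always as a statement on the dimension. In the opposite direction, it is conjectured that $\partial M$ has zero area (see \cite{Shi98}, and \cite{Lim26} for the partial results). In the dynamical plane one can go far beyond the dimension: there are quadratic Julia sets of positive area (\cite{BC12} and \cite{AL22}). In the parameter plane, as far as we know, nothing stronger than \eqref{equ:shi} has been obtained. This leaves the problem of how close $\partial M$ comes to having positive area. We show that it comes within a power of the logarithm.

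\begin{mainthm}
There is a constant $C>0$ such that for all sufficiently small $r>0$,
\begin{equation*}
\area\big(N_r(M)\setminus M\big)\geq\Big(\log\frac1r\Big)^{-C}.
\end{equation*}
\end{mainthm}

The set on the left is contained in $N_r(\partial M)$. Hence the theorem excludes every rate of decay such as $\exp(-(\log 1/r)^{a})$ with $0<a<1$, all of which are allowed by \eqref{equ:shi}. It also bears on the computation of the area of $M$ (see \cite{ES92}): a set containing $N_r(M)$ can have the area of $M$ up to an error $\tau$ only if $r\leq\exp(-\tau^{-1/C})$. We do not decide the conjecture on zero area, and our constant $C$ is not explicit.

Our argument has a feature in common with the construction by Yang of cubic Cantor Julia sets with Hausdorff dimension two \cite{Yan18}. He creates a thick Julia set in a copy of $M$ by Shishikura's parabolic bifurcation. The thickness persists on a disk of parameters, this disk reaches out of the copy to parameters with Cantor Julia sets, and the step is repeated along nested domains. We also pass from the copies to the Cantor parameters through such disks. However, for an estimate of area one has to know how large they are, and Shishikura's theorem does not provide this. We prove the following quantitative form.

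\begin{thm}\label{thm:window}
There is $a>0$ with the following property. For every small $\rho>0$, there is a disk $D$ of radius $\rho$ centered on $\partial M$ such that $\Hdim(J(P_c))\geq 2-\rho^{a}$ for all $c\in D\cap M$.
\end{thm}

For the proofs, we take the nest of copies of $M$ which shrinks to a Feigenbaum parameter whose Julia set has positive area. In the $n$-th copy we choose a map $f_n$ with a strictly preperiodic critical point. Its Julia set has zero area, but its critical point is surrounded by a trap: a set of area $e^{-Cn}$ returns to a small disk about $2^n$ times, and each return doubles the derivative. We show that these orbits persist on a parameter disk of radius $e^{-Cn}$. Then we let the critical orbit follow one of them and escape afterwards. The parameters obtained in this way lie outside $M$, have total area $e^{-Cn}$, and are within $\exp(-2^n/C)$ of $M$.

The trap is the ``black hole'' of Avila and Lyubich, and comparing the Poincar\'{e} series of consecutive renormalizations is their method (\cite{AL08} and \cite{AL22}). The passage from the dynamical plane to the parameter plane goes back to \cite{Tan90} and \cite[Theorem 1]{Shi98}. What we add is a version of this passage for orbits whose derivatives are doubly exponential in $n$, in which all losses are only exponential in $n$.

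We expect that an upper bound of the same form holds with a smaller exponent. It would imply that $\partial M$ has zero area.

\vskip0.2cm
\textit{Organization of the article}. The nest of copies is introduced in \S\ref{sec-nest}, where we estimate the Poincar\'{e} series of the maps $f_n$. The perturbation argument and the proofs of the two theorems above occupy \S\ref{sec-area}. In \S\ref{sec-other} we localize the Main Theorem, extend it to slices of cubic polynomials, and apply it to packing measures.

\section{Poincar\'{e} series in nested copies of the Mandelbrot set}\label{sec-nest}

For a quadratic-like map $g$ with critical point $0$ (see \cite{DH85}), we denote the filled-in Julia set by $K(g)$ and put $P(g):=\{g^{\circ k}(0):k\geq1\}$. We write $\D_r:=\{z:|z|<r\}$. The letter $C$ denotes positive constants which may change from line to line and never depend on $n$, and $X\asymp Y$ means $X/C\leq Y\leq CX$. The following theorem collects what we need from renormalization theory.

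\begin{thm}[{Avila-Lyubich, McMullen, Lyubich}]\label{thm:known}
There exist an integer $p\geq2$, a number $\delta$ with $|\delta|>1$, a holomorphic family of quadratic-like maps $g_\lambda$ with critical point $0$ over a disk $\Delta\ni0$, and a holomorphic function $s:\Delta\to\C^*$ such that
\begin{enumerate}
\item The set $K:=K(g_0)$ is connected, and has empty interior and positive area;
\item The map $g_0$ is renormalizable with period $p$, its little Julia sets $g_0^{\circ j}(s(0)K)$, $0\leq j<p$, are pairwise disjoint, and for $\lambda$ near $0$ and $z$ near $K$,
\begin{equation}\label{equ:renorm}
g_\lambda^{\circ p}(s(\lambda)z)=s(\lambda)\,g_{\delta\lambda}(z);
\end{equation}
\item There is a quasiconformal homeomorphism $\chi$ from $\Delta$ onto a neighborhood of a point $\chi(0)\in\partial M$ such that $K(g_\lambda)$ is connected if and only if $\chi(\lambda)\in M$. In that case $g_\lambda$ is hybrid equivalent to $P_{\chi(\lambda)}$.
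\end{enumerate}
\end{thm}

Here $P_{\chi(0)}$ is a Feigenbaum polynomial with primitive stationary combinatorics and a Julia set of positive area \cite{AL22}. The map $g_0$ is the fixed point of renormalization in its hybrid class \cite{McM96}. The family $g_\lambda$ is the unstable manifold of this fixed point in a linearizing coordinate, and $\chi$ extends the holonomy to the quadratic family along the hybrid classes \cite[\S\S4 and 6]{Lyu99}. We shall shrink $\Delta$ several times, and we often write $s$ for $s(\lambda)$.

Let $W^0$ be the range of $g_0$ and $W^i:=g_0^{-i}(W^0)$. For a large $i$ we put
\begin{equation*}
\wV:=W^i,\quad V:=W^{i+1},\quad \wU_\lambda:=g_\lambda^{-1}(\wV),\quad U_\lambda:=g_\lambda^{-1}(V).
\end{equation*}
We may assume that for small $\lambda$, the identity \eqref{equ:renorm} holds on $\wU_{\delta\lambda}$ and
\begin{equation}\label{equ:pieces}
\text{the sets } Q_j:=g_\lambda^{\circ j}(s\wU_{\delta\lambda}),\ 1\leq j\leq p, \text{ have disjoint closures in } U_\lambda.
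\end{equation}
Indeed, for $\lambda=0$ these sets shrink to the little Julia sets as $i\to\infty$. Their points stay in $W^0$ for at least $pi-O(1)$ iterations, which is more than $i+3$ for large $i$. The case of small $\lambda$ follows by continuity. Note that $Q_p=s\wV$. The map $g_\lambda:s\wU_{\delta\lambda}\to Q_1$ has degree two, and $g_\lambda^{\circ(p-j)}:Q_j\to Q_p$ is conformal.

For any $N\geq1$, we may replace $p$, $\delta$ and $s(\lambda)$ by $p^N$, $\delta^N$ and $\prod_{k=0}^{N-1}s(\delta^k\lambda)$. By induction, \eqref{equ:renorm} and \eqref{equ:pieces} remain true for small $\lambda$ \textit{with the same $V$ and $\wV$}. We keep the notation $p$, $\delta$, $s$ after this replacement. The number $N$ will be fixed in Proposition \ref{prop:step}.

The orbit of a point of $V$ is continued until it enters $V\setminus U_\lambda$, and then we say that it \textit{escapes}. For $y\in\wV$, the \textit{Poincar\'{e} series} of $g_\lambda:\wU_\lambda\to\wV$ is
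\begin{equation*}
\Theta_\lambda(y):=\sum_{k\geq0}\ \sum_{g_\lambda^{\circ k}(x)=y}|(g_\lambda^{\circ k})'(x)|^{-2}\in[1,\infty].
\end{equation*}
A change of variables shows that for measurable $X\subset V$,
\begin{equation}\label{equ:count}
\int_X\Theta_\lambda=\int_V\sharp\{k\geq0:g_\lambda^{\circ k}(z)\in X\}\,\textup{d}\area(z).
\end{equation}
All inverse branches are univalent on a disk in $\wV\setminus P(g_\lambda)$. So Koebe's theorem gives a \textit{Harnack inequality}: on a compact connected set $L\subset\wV$ we have $\sup_L\Theta_\lambda\leq C\inf_L\Theta_\lambda$, where $C$ depends only on $L$ and on a positive lower bound for $\dist(L,P(g_\lambda))$.

An orbit meets $V\setminus U_\lambda$ at most once, so the integral of $\Theta_\lambda$ over this annulus is at most $\area V$. Applying the Harnack inequality on $\overline V\setminus W^{i+3}$, we find $C_1$ independent of $N$ such that
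\begin{equation}\label{equ:outer}
\Theta_\lambda\leq C_1\text{ on }V\setminus U_\lambda,\quad\text{if $\lambda$ is small and $K(g_\lambda)$ is connected.}
\end{equation}

For $w\in s\wV$, we call a term $(k,x)$ of $\Theta_\lambda(w)$ \textit{an entry} unless $k\geq p$ and $g_\lambda^{\circ(k-p)}(x)\in s\wU_{\delta\lambda}$. Thus an entry is an orbit which does not end with an application of the renormalized map. Let $\Psi_\lambda(w)$ be the sum over the entries, and let $\psi_\lambda:=|s|^2\Psi_\lambda(0)$.

\begin{lema}\label{lema:product}
There is $C_0$ independent of $N$ such that if $\lambda$ is small and $K(g_{\delta\lambda})$ is connected, then for all $y\in\overline V$,
\begin{gather}
C_0^{-1}\psi_\lambda\leq|s|^2\Psi_\lambda(sy)\leq C_0\psi_\lambda,\label{equ:Psi}\\
C_0^{-1}\psi_\lambda\Theta_{\delta\lambda}(y)\leq|s|^2\Theta_\lambda(sy)\leq C_0\psi_\lambda\Theta_{\delta\lambda}(y).\label{equ:product}
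\end{gather}
\end{lema}

\begin{proof}
For $1\leq j<p$, the set $g_\lambda^{-1}(Q_{j+1})$ has two components $Q_j$ and $Q_j'$. The point $g_\lambda^{\circ k}(0)$ lies in the set $Q_l$ with $l\equiv k \pmod p$. If it lay in $Q_j'$, its image would lie in $Q_{j+1}$, so that $l=j$, which is absurd. Hence $Q_j'\cap P(g_\lambda)=\emptyset$.

Read backwards, an entry either stays in $Q_p,Q_{p-1},\dots,Q_1$ and stops there, or passes into some $Q_j'$. In both cases it extends to a univalent inverse branch on $Q_p=s\wV$. Koebe's theorem for the pair $V\Subset\wV$ gives \eqref{equ:Psi}. Every orbit ending at $sy$ is uniquely an entry followed by iterates of the renormalized map. Therefore
\begin{equation*}
\Theta_\lambda(sy)=\sum_{k\geq0}\ \sum_{g_{\delta\lambda}^{\circ k}(x)=y}|(g_{\delta\lambda}^{\circ k})'(x)|^{-2}\,\Psi_\lambda(sx),
\end{equation*}
and \eqref{equ:product} follows from \eqref{equ:Psi}.
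\end{proof}

Put $I(\lambda):=\int_V\Theta_\lambda^{3/2}$. The positive area of $K$ is used only in part (b) of the next result.

\begin{prop}\label{prop:step}
One can choose $N$ and then $\Delta$ so that for all $\lambda\in\Delta$:
\begin{enumerate}
\item If $K(g_{\delta\lambda})$ is connected, then $\psi_\lambda\leq C$ and $I(\lambda)\leq C\,I(\delta\lambda)$;
\item If in addition $\area K(g_\lambda)=0$, then $|s|^2\Theta_\lambda(sy)\geq2\,\Theta_{\delta\lambda}(y)$ for $y\in V$;
\item There is a fixed disk $D\Subset V\setminus\overline U_\lambda$ and an inverse branch $\varphi_\lambda:D\to sD$ of an iterate of $g_\lambda$, holomorphic in $\lambda$, such that $|\varphi_\lambda'|\geq1/C$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) This holds for any fixed $N$. Let $Z$ be the union of the little Julia sets of $g_0$, and put $Q_j^-:=g_\lambda^{\circ j}(sU_{\delta\lambda})$. Since $Z$ is a finite union of disjoint full continua, $\wV\setminus Z$ is connected. For small $\lambda$, the set $\overline V\setminus\bigcup_jQ_j^-$ lies in a fixed compact connected subset of $\wV\setminus Z$, whereas $P(g_\lambda)$ lies in an arbitrarily small neighborhood of $Z$. By \eqref{equ:outer} and the Harnack inequality,
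\begin{equation*}
\Theta_\lambda\leq C\quad\text{on }\overline V\setminus\textstyle\bigcup_jQ_j^-.
\end{equation*}
This set contains $s\,\partial V$ and $\Psi_\lambda\leq\Theta_\lambda$, so \eqref{equ:Psi} gives $\psi_\lambda\leq C$.

The conformal map $\phi_j:=s^{-1}g_\lambda^{\circ(p-j)}:Q_j^-\to V$ satisfies $|\phi_j'|\asymp1$. For $y\in Q_j^-$, the definition of the series and \eqref{equ:product} give
\begin{equation*}
\Theta_\lambda(y)\leq|(g_\lambda^{\circ(p-j)})'(y)|^2\,\Theta_\lambda(s\phi_j(y))\leq C\,\Theta_{\delta\lambda}(\phi_j(y)).
\end{equation*}
Integrating and using $I(\delta\lambda)\geq\area V$, we get $I(\lambda)\leq C\,I(\delta\lambda)$.

(b) Let $F_\lambda\subset V$ be the set of points whose orbits meet $sV$, and let $E_\lambda\subset sV$ be the set of points which never return to $sV$. We first consider $\lambda=0$ and let $N$ vary. The orbit of almost every point of $K$ converges to $\overline{P(g_0)}\subset Z$ (see \cite[Theorem 3.9]{McM94}). It then accumulates on $sK$, and so
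\begin{equation*}
\area F_0\geq\area K.
\end{equation*}
An orbit ending at its first visit to $sV$ is an entry. Hence \eqref{equ:Psi} gives
\begin{equation*}
\area K\leq\area F_0\leq\int_{sV}\Psi_0\leq C_0\psi_0\area V.
\end{equation*}
Let $F'_N$ be the set of points which visit $sV$ at least once but only finitely many times. By \eqref{equ:count} and \eqref{equ:Psi},
\begin{equation*}
\area F_N'=\int_{E_0}\Theta_0\geq C_0^{-1}\psi_0\,|s|^{-2}\area E_0.
\end{equation*}
Suppose that a point lies in $F'_N$ for infinitely many $N$. Since $s\to0$ as $N\to\infty$, its orbit hits or accumulates at the recurrent point $0$. But then it lies in no $F_N'$. Thus $\area F'_N\to0$ by dominated convergence, and the last two displays show that $|s|^{-2}\area E_0\to0$.

Put $\tau:=\area K/(4C_0^2C_1)$ and fix $N$ so that $|s|^{-2}\area E_0<\tau$. The sets $F_0$ and $sV\setminus E_0$ are open, and membership in them is witnessed by finite orbits. So their compact subsets are contained in $F_\lambda$ and $s(\lambda)V\setminus E_\lambda$, respectively, when $\lambda$ is small. After shrinking $\Delta$, we have
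\begin{equation*}
\area F_\lambda\geq\tfrac12\area K\quad\text{and}\quad\area E_\lambda\leq\tau|s|^2.
\end{equation*}
If $\area K(g_\lambda)=0$, then almost every point of $F_\lambda$ escapes and has a last visit to $sV$. Moreover, $E_\lambda\subset s(V\setminus U_{\delta\lambda})$. By \eqref{equ:count}, \eqref{equ:product} and \eqref{equ:outer},
\begin{equation*}
\tfrac12\area K\leq\area F_\lambda=\int_{E_\lambda}\Theta_\lambda\leq C_0C_1\psi_\lambda\tau.
\end{equation*}
This means $\psi_\lambda\geq2C_0$, and (b) follows from \eqref{equ:product}.

(c) The continuum $K$ contains $0$ and is not contained in $s(0)V$. So there is $y\in V\setminus\overline U_0$ with $s(0)y\in K$. Let $D$ be a small disk centered at $y$. The preimages of $y$ accumulate at every point of $K$, and the derivatives of the corresponding inverse branches tend to zero because $\Theta_0(y)<\infty$. Hence one of these branches maps $\overline D$ into $s(0)D$. It persists for small $\lambda$.
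\end{proof}

Misiurewicz parameters are dense in $\partial M$. So we can fix $\mu_0\in\Delta$ such that the critical point of $g_{\mu_0}$ is strictly preperiodic. We also fix $\eta>0$ with $\D_{20\eta}\Subset U_{\mu_0}\setminus P(g_{\mu_0})$. For $\lambda=\delta^{-n}\mu$ with $\mu$ near $\mu_0$, we put $S_n(\lambda):=\prod_{k=0}^{n-1}s(\delta^k\lambda)$, so that
\begin{equation}\label{equ:deep}
g_\lambda^{\circ p^n}(S_n(\lambda)z)=S_n(\lambda)\,g_\mu(z).
\end{equation}
Finally, we define
\begin{equation*}
\lambda_n:=\delta^{-n}\mu_0,\quad f_n:=g_{\lambda_n},\quad R:=\eta|S_n(\lambda_n)|,\quad B:=\D_R.
\end{equation*}
Then $e^{-Cn}\leq R\leq C$. By \eqref{equ:pieces} and induction, the set $P(f_n)$ has at most $e^{Cn}$ points and is disjoint from $20B=\D_{20R}$.

\begin{prop}\label{prop:series}
For all $n\geq1$, we have
\begin{equation*}
I(\lambda_n)\leq e^{Cn},\qquad\sup_B\Theta_{\lambda_n}\leq e^{Cn},\qquad\int_B\Theta_{\lambda_n}\geq\pi\eta^22^n.
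\end{equation*}
\end{prop}

\begin{proof}
We first check that $I(\mu_0)<\infty$. By \eqref{equ:outer} and the Harnack inequality, $\Theta_{\mu_0}$ is locally bounded outside the finite set $P(g_{\mu_0})$. Take a small disk centered at a point $x$ of this set. An orbit passes through $0$ at most once, so each pullback of the disk is either univalent or a double cover branched over $x$. The inverse branches thus have the form $\phi(y-x)$ or $\phi(\pm\sqrt{y-x})$ with $\phi$ univalent. By Koebe's theorem, $\Theta_{\mu_0}(y)\leq C/|y-x|$ near $x$, and hence $I(\mu_0)<\infty$.

Proposition \ref{prop:step}(a) and \eqref{equ:product} now give the first two inequalities. In particular, $\int_V\Theta_{\lambda_n}<\infty$. By \eqref{equ:count}, almost every orbit of $f_n$ escapes. So Proposition \ref{prop:step}(b) applies to $\lambda_1,\dots,\lambda_n$, and gives
\begin{equation*}
|S_n(\lambda_n)|^2\,\Theta_{\lambda_n}(S_n(\lambda_n)y)\geq2^n\Theta_{\mu_0}(y)\geq2^n.
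\end{equation*}
Integration over $\D_\eta$ yields the third inequality.
\end{proof}

\section{Areas of the parameters outside the copies}\label{sec-area}

The Main Theorem will be a consequence of the following statement about the family $g_\lambda$.

\begin{thm}\label{thm:area}
For every large $n$, there is a set $Y_n\subset\Delta$ with $\area Y_n\geq e^{-Cn}$ such that for every $\lambda\in Y_n$, the critical point of $g_\lambda$ escapes, and $\lambda$ is within $\exp(-2^n/C)$ of a parameter whose critical point is periodic.
\end{thm}

We prepare three lemmas. The first one selects the orbits of $f_n$ which stay in the trap for a long time and keep away from $P(f_n)$.

\begin{lema}\label{lema:branch}
There is $A>0$ such that for large $n$ we have $\varepsilon:=e^{-An}\leq R$, and there exist an integer $1\leq j\leq1/\varepsilon$ and a family $\MH$ of inverse branches of $f_n^{\circ j}$ on $20B$ satisfying
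\begin{enumerate}
\item $h(2B)\subset\frac32B$ and $|h'(y)|\asymp|h'(0)|\leq\exp(-2^n/C)$ for $h\in\MH$ and $y\in2B$;
\item $\sum_{h\in\MH}|h'(0)|^2\geq e^{-Cn}$;
\item $\dist(f_n^{\circ i}(h(y)),P(f_n))\geq\varepsilon/C$ for $h\in\MH$, $y\in2B$ and $0\leq i\leq j$.
\end{enumerate}
\end{lema}

\begin{proof}
Write $f=f_n$ and $\Theta=\Theta_{\lambda_n}$, and put $m:=\lfloor\pi\eta^22^{n-1}/\area V\rfloor$. Let $B_m$ be the set of points of $B$ which return to $B$ at least $m$ times. An orbit meets $B\setminus B_m$ at most $m$ times. Hence \eqref{equ:count} gives $\int_{B\setminus B_m}\Theta\leq m\area V$. By Proposition \ref{prop:series} we get $\int_{B_m}\Theta\geq\pi\eta^22^{n-1}$, and therefore
\begin{equation*}
\area B_m\geq e^{-Cn}.
\end{equation*}
We discard two sets, using \eqref{equ:count} and H\"{o}lder's inequality. The points whose orbits have more than $1/\varepsilon$ terms cover an area of at most $\varepsilon\int_V\Theta\leq e^{Cn}\varepsilon$. The points whose orbits meet $X:=N_\varepsilon(P(f))\cap V$ cover an area of at most
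\begin{equation*}
\int_X\Theta\leq I(\lambda_n)^{2/3}(\area X)^{1/3}\leq e^{Cn}\varepsilon^{2/3}.
\end{equation*}
So if $A$ is large, half of the area of $B_m$ remains. For some $j\leq1/\varepsilon$, the set $B^*$ of the remaining points whose $m$-th return occurs at time $j$ has area at least $e^{-Cn}$. Let $\MH$ consist of the inverse branches $h$ of $f^{\circ j}$ on $20B$ for which $h(B)$ meets $B^*$. They are univalent because $20B\cap P(f)=\emptyset$.

Each return to $B$ at least doubles the derivative. To see this, suppose that $w$ and $y=f^{\circ i}(w)$ lie in $B$, where $i\geq1$. The inverse branch on $20B$ which sends $y$ to $w$ omits $0$, since $f^{\circ i}(0)\notin20B$. By Koebe's one-quarter theorem,
\begin{equation*}
\frac{19R}{4\,|(f^{\circ i})'(w)|}\leq|w|<R.
\end{equation*}
Thus each $h\in\MH$ has $|h'|\leq2^{-m}$ at some point of $B$, and (a) follows from Koebe's distortion theorem. Part (b) holds because the sets $h(B)$ cover $B^*$.

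For (c), note that $f^{\circ i}\circ h$ is univalent on $20B$ and omits every $x\in P(f)$. By Koebe's theorem again, the values of $|f^{\circ i}\circ h-x|$ on $2B$ are comparable to each other. One of them is at least $\varepsilon$.
\end{proof}

The derivatives of these branches are far smaller than $\varepsilon$. Nevertheless, the branches survive on a parameter disk whose radius is a fixed power of $\varepsilon$.

\begin{lema}\label{lema:persist}
For large $n$ and $|\lambda-\lambda_n|<\varepsilon^6$, each $h\in\MH$ has a continuation $h_\lambda$, which is an inverse branch of $g_\lambda^{\circ j}$ on $2B$ depending holomorphically on $\lambda$. We have
\begin{equation*}
|h_\lambda-h|\leq\varepsilon^3\quad\text{and}\quad|h_\lambda'|\asymp|h'(0)|\quad\text{on }2B,
\end{equation*}
and the sets $h_\lambda(2B)$, $h\in\MH$, are pairwise disjoint.
\end{lema}

\begin{proof}
Fix $y\in2B$ and put $f=f_n$ and $z_i=f^{\circ i}(h(y))$ for $0\leq i\leq j$. By Lemma \ref{lema:branch}(c), the disk of radius $\varepsilon/C$ around $z_l$ lies in $V\setminus P(f)$. The inverse branches on it take values in the bounded set $V$, so Cauchy's estimate gives
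\begin{equation}\label{equ:back}
|(f^{\circ(l-i)})'(z_i)|\geq\varepsilon/C\quad\text{for }0\leq i\leq l\leq j.
\end{equation}
We look for an orbit $z_i+w_i$ of $g_\lambda$ with $w_j=0$. Put
\begin{equation*}
e_i(w):=g_\lambda(z_i+w)-z_{i+1}-f'(z_i)w.
\end{equation*}
For $|w|\leq\varepsilon^3$, we have $|e_i(w)|\leq C\varepsilon^6$ and $|e_i'(w)|\leq C\varepsilon^3$. The equations $w_{i+1}=f'(z_i)w_i+e_i(w_i)$ are equivalent to
\begin{equation*}
w_i=-\sum_{l=i}^{j-1}\frac{e_l(w_l)}{(f^{\circ(l+1-i)})'(z_i)}\qquad(0\leq i<j).
\end{equation*}
Consider the right side as a map on the set $\max_i|w_i|\leq\varepsilon^3$. By \eqref{equ:back} and $j\leq1/\varepsilon$, it is bounded by $C\varepsilon^4$ and has Lipschitz constant at most $C\varepsilon$. So it has a unique fixed point, which is holomorphic in $(\lambda,y)$. We define $h_\lambda(y):=z_0+w_0$.

Since $|f'(z_i)|\geq\varepsilon/C$, we have $g_\lambda'(z_i+w_i)/f'(z_i)=1+O(\varepsilon^2)$. The product of these $j$ ratios is $1+O(\varepsilon)$, which proves the estimate for $h_\lambda'$.

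Suppose that $h_\lambda(y)=\tilde h_\lambda(\tilde y)$ with $h,\tilde h\in\MH$. Applying $g_\lambda^{\circ j}$, we get $y=\tilde y$. The two unperturbed orbits then end at the same point and stay within $2\varepsilon^3$ of each other. As $f$ is injective on the disk of radius $\varepsilon/C$ around each $z_i$ with $i<j$, they coincide. Hence $h=\tilde h$.
\end{proof}

The last lemma brings the critical orbit into $B$, and provides an exit from $B$.

\begin{lema}\label{lema:para}
For large $n$, there exist a univalent map $\ell:4B\to\Delta$, an integer $t\geq1$ and a disk $B'\subset B$ of radius at least $e^{-Cn}$ such that for all $w\in4B$,
\begin{enumerate}
\item $|\ell(w)-\lambda_n|<\varepsilon^6$ and $e^{-Cn}\leq|\ell'(w)|\leq C/R$;
\item $g_{\ell(w)}^{\circ t}(0)=w$;
\item Every point of $B'$ escapes under $g_{\ell(w)}$.
\end{enumerate}
\end{lema}

\begin{proof}
Throughout the proof, $\lambda=\delta^{-n}\mu$ with $\mu$ near $\mu_0$. Since $S_n(\lambda)=\prod_{k=1}^ns(\delta^{-k}\mu)$, we have, uniformly in $n$,
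\begin{equation}\label{equ:ratio}
S_n(\lambda)/S_n(\lambda_n)=1+O(|\mu-\mu_0|).
\end{equation}

We begin with $B'$. The point $0$ lies in the Julia set of $g_{\mu_0}$. As in Proposition \ref{prop:step}(c), there is an inverse branch $\theta_\mu:D\to\D_{\eta/2}$ of an iterate of $g_\mu$, holomorphic in $\mu$, with $|\theta_\mu'|\geq1/C$. Put $\widehat\varphi_\lambda:=\varphi_\lambda/s(\lambda):D\to D$ and
\begin{equation*}
\Phi_\mu:=S_n(\lambda)\cdot\theta_\mu\circ\widehat\varphi_{\delta^{n-1}\lambda}\circ\cdots\circ\widehat\varphi_{\delta\lambda}\circ\widehat\varphi_\lambda:D\to B.
\end{equation*}
By \eqref{equ:renorm}, this is an inverse branch of an iterate of $g_\lambda$. So all points of $\Phi_\mu(D)$ escape. Since $|\Phi_\mu'|\geq e^{-Cn}$, this set contains a disk of radius $e^{-Cn}$ around the image of the center of $D$. That image is a bounded holomorphic function of $\mu$ on a neighborhood of $\mu_0$ independent of $n$. Hence there are $A'>0$ and a disk $B'\subset B$ of radius at least $e^{-Cn}$ which escapes whenever $|\mu-\mu_0|\leq e^{-A'n}$.

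To construct $\ell$, let $\beta=g_{\mu_0}^{\circ l}(0)$ be a repelling periodic point with period $q$. Let $\kappa(\mu)$ be the multiplier of its continuation and $L_\mu$ a local linearizing map, so that $g_\mu^{\circ q}(L_\mu(\zeta))=L_\mu(\kappa(\mu)\zeta)$. We write
\begin{equation*}
g_\mu^{\circ l}(0)=L_\mu(b(\mu)),\qquad b(\mu)=b_0(\mu-\mu_0)^d+\cdots,\quad b_0\neq0,\ d\geq1.
\end{equation*}
The function $b$ does not vanish identically, since $\chi$ is injective and there are only countably many Misiurewicz parameters. The preimages of $0$ accumulate at $\beta$, and $\Theta_{\mu_0}(0)<\infty$. So an inverse branch of some $g_{\mu_0}^{\circ i}$ maps $\D_{10\eta}$ onto $L_{\mu_0}(G)$, where $G$ is compactly contained in the punctured domain of $L_{\mu_0}$. Let $G'$ be a domain which $u\mapsto b_0u^d$ maps conformally onto $G$, and choose $\sigma$ with $\sigma^d=1/\kappa(\mu_0)$.

For $\mu=\mu_0+\sigma^ku$ with $u\in G'$, we have $\kappa(\mu)^kb(\mu)\to b_0u^d$ uniformly as $k\to\infty$. Put $t=p^n(l+qk+i)$. By \eqref{equ:deep} and \eqref{equ:ratio},
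\begin{equation*}
\frac{g_\lambda^{\circ t}(0)}{S_n(\lambda_n)}\longrightarrow g_{\mu_0}^{\circ i}\big(L_{\mu_0}(b_0u^d)\big)\quad\text{as }k\to\infty,
\end{equation*}
uniformly in $u\in G'$ and in $n$. The limit is a conformal map from $G'$ onto $\D_{10\eta}$. Therefore, for all $k$ beyond a bound independent of $n$, the map $\lambda\mapsto g_\lambda^{\circ t}(0)$ has a univalent inverse $\ell$ on $4B$, with
\begin{equation*}
|\delta^n\ell(w)-\mu_0|\leq C|\sigma|^k\quad\text{and}\quad|\ell'(w)|\asymp|\delta|^{-n}|\sigma|^k/R.
\end{equation*}
We take the least $k$ for which the first bound is smaller than $\min\{\varepsilon^6,e^{-A'n}\}$. Then $k\asymp n$, and (a), (b) and (c) hold.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{thm:area} and the Main Theorem}]
Fix $h\in\MH$ and $y\in2B$. By Lemmas \ref{lema:branch} and \ref{lema:persist}, the holomorphic map
\begin{equation*}
w\mapsto h_{\ell(w)}(y),\qquad w\in4B,
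\end{equation*}
stays within $\varepsilon^3$ of the point $h(y)\in\frac32B$. Since $\varepsilon\leq R$, for large $n$ it maps $2B$ compactly into itself, with derivative at most $1/2$ in modulus. Let $w_h(y)\in2B$ be its fixed point. The implicit function theorem shows that $w_h$ is holomorphic and $|w_h'|\asymp|h'(0)|$. By Lemma \ref{lema:para}(b),
\begin{equation}\label{equ:land}
g_\lambda^{\circ(t+j)}(0)=y\quad\text{for }\lambda=\ell(w_h(y)).
\end{equation}
If $w_h(y)=w_{\tilde h}(\tilde y)=w$, then $h_{\ell(w)}(y)=\tilde h_{\ell(w)}(\tilde y)$, and so $h=\tilde h$ and $y=\tilde y$. Hence the maps $\ell\circ w_h$ are injective and have disjoint images. We define
\begin{equation*}
Y_n:=\bigcup_{h\in\MH}\ell(w_h(B')).
\end{equation*}
By Lemmas \ref{lema:branch}(b) and \ref{lema:para},
\begin{equation*}
\area Y_n\geq e^{-Cn}\area B'\sum_{h\in\MH}|h'(0)|^2\geq e^{-Cn}.
\end{equation*}
For $\lambda=\ell(w_h(y))\in Y_n$, the critical orbit enters $B'$ by \eqref{equ:land}, and then escapes. At the parameter $\ell(w_h(0))$ the critical point is periodic, again by \eqref{equ:land}. The distance between the two parameters is at most $C|h'(0)|\leq\exp(-2^n/C)$. This proves Theorem \ref{thm:area}.

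Now we apply $\chi$. On compact sets, a quasiconformal map and its inverse are H\"{o}lder continuous, and the area of the image of a set is bounded below by a constant times a fixed power of the area of the set (see \cite{Ast94}). By Theorem \ref{thm:known}(c), for large $n$,
\begin{equation*}
\chi(Y_n)\subset N_{r_n}(M)\setminus M\quad\text{and}\quad\area\chi(Y_n)\geq e^{-Cn},
\end{equation*}
where $r_n:=\exp(-2^n/C)$. Given a small $r$, let $n$ be the least integer with $r_n\leq r$. Then $2^n\leq C\log(1/r)$, and so $e^{-Cn}$ is bounded below by a fixed negative power of $\log(1/r)$. The Main Theorem follows.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{thm:window}}]
Let $|\lambda-\lambda_n|<\varepsilon^6$. The branches $h_\lambda$, $h\in\MH$, map $2B$ compactly into itself and have disjoint images. They generate a hyperbolic subset of the Julia set of $g_\lambda$. By \cite[Lemma 2.2]{Shi98} and Lemma \ref{lema:branch}, its dimension $\alpha$ satisfies
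\begin{equation*}
1\geq\sum_{h\in\MH}\inf_{2B}|h_\lambda'|^\alpha\geq e^{-Cn}\exp\big((2-\alpha)2^n/C\big).
\end{equation*}
Hence $2-\alpha\leq Cn2^{-n}$. If $\chi(\lambda)\in M$, the hybrid conjugacy between $g_\lambda$ and $P_{\chi(\lambda)}$ has bounded dilatation, because the moduli of the annuli $V\setminus\overline U_\lambda$ are bounded below. By Astala's theorem \cite{Ast94}, it changes $2-\alpha$ by at most a bounded factor. Finally, the image of $\{|\lambda-\lambda_n|<\varepsilon^6\}$ under $\chi$ contains a disk of radius $e^{-Cn}$ around the Misiurewicz parameter $\chi(\lambda_n)\in\partial M$. It remains to take the largest $n$ with $e^{-Cn}\geq\rho$.
\end{proof}

\section{Some other consequences}\label{sec-other}

In this section, $\Lambda$ is either the quadratic family or one of the Branner-Hubbard slices $\mathscr{L}^+(\zeta)$ of cubic polynomials, in which one critical point escapes at a prescribed position (see \cite{BH88} and \cite{Yan18}). We identify $\Lambda$ with a plane domain and denote its bifurcation locus by $\mathscr{B}$.

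\subsection{Local estimates}

The thickness found above is present near every point of $\mathscr{B}$, with one common exponent.

\begin{thm}\label{thm:local}
There is a universal constant $C'>0$ such that for every open set $U\subset\Lambda$ meeting $\mathscr{B}$ and all sufficiently small $r>0$,
\begin{equation*}
\area N_r(\mathscr{B}\cap U)\geq\Big(\log\frac1r\Big)^{-C'}.
\end{equation*}
\end{thm}

\begin{proof}
In both families there is only one active critical point, and it is simple. By McMullen's universality theorem \cite{McM00}, the set $\mathscr{B}\cap U$ contains images of $\partial M$ under quasiconformal maps with dilatation arbitrarily close to $1$. Let $\phi$ be such a map with dilatation at most $2$. Near $M$ it is H\"{o}lder continuous with exponent $1/2$, and $\area\phi(X)\geq(\area X)^2/C_\phi$ by \cite{Ast94}. For small $r$, the set $N_r(\mathscr{B}\cap U)$ therefore contains $\phi(N_{r^3}(\partial M))$. The result follows with $C'=2C+1$, where $C$ is the constant of the Main Theorem.
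\end{proof}

\subsection{Packing measures}

For a gauge function $\omega$, the \textit{packing premeasure} of a set $X$ is the limit, as $r\to0$, of the supremum of $\sum\omega(r_i)$ over families of disjoint disks centered in $X$ with radii $r_i\leq r$. The \textit{packing measure} of $X$ is the infimum of the sums of the premeasures over countable covers of $X$.

\begin{thm}
Let $\omega(r)=r^2(\log1/r)^{C'+1}$ for small $r$. Then the packing measure of $\mathscr{B}$ with respect to $\omega$ is not $\sigma$-finite. In particular, this holds for $\partial M$.
\end{thm}

\begin{proof}
A maximal family of disjoint disks of radius $r$ centered in $X$ has at least $\area N_r(X)/(9\pi r^2)$ members. By Theorem \ref{thm:local}, every nonempty relatively open subset of $\mathscr{B}$ has infinite premeasure. A set and its closure have the same premeasure, so every subset with finite premeasure is nowhere dense in $\mathscr{B}$.

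If the packing measure were $\sigma$-finite, then $\mathscr{B}$ would be covered by countably many such sets $X_1,X_2,\dots$. Choose disks $D_1\Supset D_2\Supset\cdots$ in $\Lambda$, each meeting $\mathscr{B}$, with $D_k\cap X_k=\emptyset$. Their intersection contains a point of $\mathscr{B}$ which lies in no $X_k$. This is a contradiction.
\end{proof}

\end{document}
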